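\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\Z}{{\bf Z}}
\newcommand{\Q}{{\bf Q}}
\newcommand{\R}{{\bf R}}
\newcommand{\C}{{\bf C}}
\newcommand{\LL}{{\cal L}}
\newcommand{\UU}{{\cal U}}
\newcommand{\rKO}{\widetilde{KO}}
\newcommand{\ch}{{\rm ch}}
\newcommand{\sect}[1]{\par\bigskip\bigskip{\bf #1}\par\nopagebreak\medskip}
\newcommand{\stat}[1]{\par\medskip\noindent{\bf #1}\ }
\newcommand{\pf}{\par\medskip{\it Proof}. }
\newcommand{\fin}{\ $\Box$\par\medskip}
\title{Closed geodesics and Hitchin spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that the mod 2 index of the Dirac operator vanishes on every
homotopy sphere of dimension $8k+1$ or $8k+2$, $k\geq 1$, all of whose
geodesics are closed. Thus the Hitchin spheres, which make up half of the
homotopy spheres in these dimensions, carry no such metric.
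\end{abstract}

\noindent\underline{R\'esum\'e fran\c{c}ais} Nous montrons que l'indice
modulo 2 de l'op\'erateur de Dirac s'annule sur toute sph\`ere d'homotopie
de dimension $8k+1$ ou $8k+2$, $k\geq 1$, dont toutes les g\'eod\'esiques
sont ferm\'ees. Les sph\`eres de Hitchin n'admettent donc aucune m\'etrique
de ce type.

\medskip

\noindent\underline{Titre fran\c{c}ais} G\'eod\'esiques ferm\'ees et
sph\`eres de Hitchin.

\sect{\S 1. Besse metrics and the $\alpha$-invariant}

Let $M$ be a closed simply connected Riemannian manifold all of whose
geodesics are closed. By results of Bott, Samelson and McCleary, $M$ has
the integral cohomology ring of a compact rank one symmetric space (cf.
[Be, Chap.~7], [RW]). Besse [Be, 7.72] asked whether $M$ must be
diffeomorphic to such a space, at least when the geodesics are simple and
of equal length. This is recorded as open in [COS, Sect.~3.1]. For spheres,
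the problem is to decide which exotic spheres, if any, carry such a metric.
We settle it for the exotic spheres which are detected by the Dirac
operator.

\stat{Definition 1.1} A {\it Besse metric} is a smooth Riemannian metric
all of whose geodesics are closed. They are not required to be simple or of
equal length.

\medskip

For a closed spin $n$-manifold $M$, let $\alpha(M)\in KO^{-n}({\rm pt})$ be
the real index of the Dirac operator. On the group of homotopy $n$-spheres,
$n\geq 5$, $\alpha$ is a homomorphism onto $\Z/2$ if $n\equiv 1,2$ mod $8$,
and is zero otherwise. The homotopy spheres with $\alpha\neq 0$ are called
{\it Hitchin spheres} (cf. [H]).

\stat{Theorem 1.2} {\it Let $M$ be a homotopy sphere of dimension
$n\geq 5$ which carries a Besse metric. Then $\alpha(M)=0$. Equivalently,
every Riemannian metric on a Hitchin sphere has a geodesic which is not
closed.}

\medskip

By Stolz [S], a closed simply connected spin manifold of dimension at least
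five with $\alpha=0$ admits positive scalar curvature. This gives

\stat{Corollary 1.3} {\it A homotopy sphere of dimension at least five
which carries a Besse metric also carries a metric of positive scalar
curvature. In particular, this holds for every simply connected Besse
manifold of odd dimension at least five.}

\medskip

To our knowledge, no exotic sphere has been excluded in the literature.
Radeschi and Wilking [RW] proved that for a Besse metric on a topological
sphere of dimension at least four, all prime geodesics have the same
length. Weinstein [We] and Yang [Y] computed the volume of such a metric.
Neither result restricts the smooth structure. The sphere is known to be
round under the stronger Blaschke hypothesis ([Be, App.~D], [We], [Y]). In
the opposite direction, there are exotic examples if one asks only that the
geodesics through one point be closed ([BB], [QT], [TZ]).

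A Besse metric provides neither a sign for the scalar curvature nor a group
action on $M$. So one cannot appeal to [H], or to the vanishing theorems
for circle actions of Atiyah-Hirzebruch [AH] and Lee [L]. We use the action
of $O(2)$ on the free loop space. In Section 2 we compare its energy
filtration with that of the round sphere. In Section 3 we determine certain
Pontryagin classes of the negative bundles by localization. In Section 4 we
find $\alpha(M)$ in the $KO$-Thom class at the doubly covered geodesics, by
means of the loop cohomology product of Goresky and Hingston [GH]. Sections
5 and 6 show that these two computations force $\alpha(M)=0$.

\sect{\S 2. A comparison theorem for the energy filtration}

Let $M$ be as in Theorem 1.2. By [RW], we may assume that all prime
geodesics have length $1$. We identify $M$ with $S^n$ by a homeomorphism. A
superscript $0$ refers to the standard smooth structure and the round
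metric with great circles of length $1$. In explicit formulas we use the
unit sphere of $\R^{n+1}$.

Let $G=O(2)$ act on $\R/\Z$. Let $\Z_d\subset S^1\subset G$ be the
rotation subgroups, let $\rho(t)=-t$ and let $h(t)=t+\frac12$. Let $\zeta$
be the standard character of $S^1$, and put $z=c_1(\zeta)$. Equivariant
cohomology is that of Borel.

Let $\Lambda$ be the $G$-space of continuous loops in $M$. It contains $M$
as the constant loops and does not depend on the smooth structure. Let
$\LL$ be the manifold of $H^1$ loops. The inclusion $\LL\to\Lambda$ is a
weak equivalence on all fixed point sets. Put
$$\ell(\gamma)=\Big(\int_0^1|\dot\gamma|^2dt\Big)^{1/2},\qquad
\LL_m=\{\ell\leq m+\tfrac12\}.$$
The energy $\ell^2$ is a Morse-Bott function ([Wi], [RW, Sect.~1]). Its
critical manifold $B_m$ at $\ell=m\geq 1$ is a copy of the unit tangent
bundle, on which $G/\Z_m$ acts freely. Let $E_m\to B_m$ be the negative
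bundle, spanned by the negative eigenvectors of the Jacobi operator, and
let $T_m$ be its Thom space. We write $E=E_1$.

Morse theory gives finite $G$-complexes $K_0=M$ and
$K_m=K_{m-1}\cup D(E_m)$, with compatible $G$-homotopy equivalences
$K_m\to\LL_m$. We arrange that $\ell\leq m$ on $K_m$, with equality exactly
on $B_m$, and that the map is the exponential map near $B_m$. Put
$K=\bigcup K_m$.

Since the Poincar\'e map is the identity, Bott's iteration formula reads
${\rm rk}\,E_m=m\,{\rm rk}\,E+(m-1)(n-1)$ (cf. [Bo], [Wi]). So the lowest
homology class of $T_1$ survives in $(\Lambda,M)$, whose first nonzero
homology is in degree $n-1$. Hence
$${\rm rk}\,E_m=q_m:=(2m-1)(n-1).\eqno(2.1)$$
The reduced cohomology of $T_m$ lies in the degrees
$q_m+\{0,n-1,n,2n-1\}$. As $n\geq 5$, all connecting maps vanish for degree
reasons, and
$$H^*(\Lambda,M;\Z)\cong\bigoplus_{m\geq 1}\widetilde H^*(T_m;\Z),
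\eqno(2.2)$$
with at most one nonzero summand in each degree.

Let $X=B_1/S^1$ be the manifold of oriented geodesics, and let
$\omega\in H^2(X;\Z)=H^2_{S^1}(B_1;\Z)$ be the image of $z$. Its pull-back
to $H^2_{S^1}(B_m)$ is $mz$. The next lemma is due to Weinstein [We] and
Yang [Y]. We include a proof, since our geodesics need not be simple.

\stat{Lemma 2.1} {\it $H^*(X;\Z)$ is torsion free and lies in even degrees,
and $\langle\omega^{n-1},[X]\rangle=\pm 2$. If $n$ is even,
$H^*(X;\Z[\frac12])=\Z[\frac12][\omega]/(\omega^n)$. If $n$ is odd, there
is one further summand $\Z[\frac12]\eta$, where $\deg\eta=n-1$,
$\omega\eta=0$ and $\rho^*\eta=-\eta$.}

\pf The map $X\to BS^1$ is $(n-1)$-connected, which with Poincar\'e duality
gives the first assertion. If $n$ is even, $H^n(B_1)=\Z/2$, so by the Gysin
sequence $\omega^{n/2}$ is twice a generator. The lemma follows in this
case.

If $n$ is odd, $H^{n-1}(X)$ is a unimodular lattice of rank two in which
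$\omega^{(n-1)/2}$ is primitive. Let $\eta$ be the fibre integral, for
$B_1\to X$, of the pull-back of a generator of $H^n(M)$. Then
$\omega\eta=0$ and $\rho^*\eta=-\eta$. Integrating the same generator along
loops gives a generator of $H^{n-1}(\Lambda,M)$ whose square is twice a
generator, as in $\Omega S^n$. By (2.2), its restriction to $B_1$ is, up to
sign, the Euler class of $E$, and this is twice a generator of
$H^{n-1}(B_1)$. That restriction is also the pull-back of $\eta$, so
$\langle\eta^2,[X]\rangle=\pm 2$. Two orthogonal primitive vectors spanning
a sublattice of finite index in a unimodular lattice have the same square
up to sign.\fin

\stat{Theorem 2.2} {\it The map $K^0\to\LL^0\subset\Lambda$ is
$G$-homotopic in $\Lambda$, relative to $M$, to a $G$-map $f:K^0\to\LL$
with $f(K^0_m)\subset\LL_m$ for all $m$. The induced $G$-maps
$f_m:T^0_m\to T_m$ are homology isomorphisms, and so are their restrictions
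to the fixed point sets of $\Z_d$ for $d\,|\,m$.}

\pf Let $U_m$ generate $H^{q_m}_{S^1}(\LL,\LL_{m-1};\Z)\cong\Z$. It
restricts to the equivariant Thom class on $T_m$. We also write $U_m$ for
its image in ${\cal H}^*=H^*_{S^1}(\Lambda,M;\Q)$. By Lemma 2.1, the
reduced rational equivariant cohomology of each $T_m$ lies in degrees
congruent to $n-1$ mod $2$, so all connecting maps vanish in this theory.

Start with any lift $f$ of $K^0\to\Lambda$ to $\LL$, up to $G$-homotopy
relative to $M$. Assume inductively that $f(K^0_l)\subset\LL_l$ for $l<m$,
and that $U_l=\pm U^0_l$ in ${\cal H}^*$ for $l\leq m$. This holds for
$m=1$.

{\it Step 1. We show that $U_{m+1}=\pm U^0_{m+1}$.} Put $q=q_{m+1}$. Then
${\cal H}^q$ has the basis $U_{m+1}$, $z^{n-1}U_m$. By (2.2), the groups
$H^q(\Lambda,M;\Z)$ and $H^{q+1}(\Lambda,M;\Z)$ are infinite cyclic. The
first is generated by the image of $U_{m+1}$, and a generator $\delta$ of
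the second corresponds to the top class of $T_m$.

Consider the Gysin image $\pi_!\delta\in{\cal H}^q$. Its nonequivariant
image is obtained by integrating $\delta$ over the circle action. By
Menichi's computation of this operator for spheres [M], it is $2m+1$ times
a generator. On the other hand, $S^1$ covers each orbit in $B_m$ $m$ times.
So $\pi_!$ sends the top class of $B_m$ to $m$ times that of $X$, which is
$\pm\frac12m^nz^{n-1}$ by Lemma 2.1. Thus, with suitable signs for the
generators,
$$\pi_!\delta=(2m+1)U_{m+1}+\tfrac12m^nz^{n-1}U_m
=(2m+1)U^0_{m+1}\pm\tfrac12m^nz^{n-1}U_m.\eqno(2.3)$$
Suppose that the last sign is negative. The class $f^*U_{m+1}$ is an
integral class of $(K^0,K^0_{m-1})$, and by (2.3) its restriction to
$T^0_m$ is rationally $\pm\frac{m^n}{2m+1}z^{n-1}U^0_m$. But
$z^{n-1}U^0_m$ generates $\widetilde H^q_{S^1}(T^0_m;\Z[\frac1{2m}])$, and
$2m+1>1$ is prime to $2m$. This is a contradiction, and the claim follows.

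The classes $\pi_!\delta$, $U_{m+1}$ and $z^{n-1}U_m$ are eigenvectors of
$\rho$. So (2.3) also shows that $\rho$ acts on $U_{m+1}$ and on
$z^{n-1}U^0_m$ by the same sign.

{\it Step 2. We deform $f|_{K^0_m}$ into $\LL_m$, relative to $K^0_{m-1}$.}
The isotropy groups on $K^0_m\setminus K^0_{m-1}$ are the $\Z_d$ with
$d\,|\,m$. We treat them in decreasing order. Put $l=m/d$ and
$Y=(K^0_m)^{\Z_d}$. Let $Y'\subset Y$ consist of the points which lie in
$K^0_{m-1}$ or have larger isotropy. We may assume that
$f(Y')\subset\LL_m$.

Through $d$-fold iteration we identify $G/\Z_d$ with $G$, and
$(\LL^{\Z_d},\LL_m^{\Z_d})$ with $(\LL,\LL_l)$ up to $G$-homotopy. This
pair of simply connected spaces is $(q_{l+1}-1)$-connected, and its next
homotopy group is $\Z$, detected by $U_{l+1}$. The group $G$ acts freely on
$Y\setminus Y'$, which is the complement in $E^0_l$ of finitely many
subbundles of codimension at least two. So $(Y\setminus Y')/G$ is a
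connected manifold of dimension $q_l+2n-2=q_{l+1}$.

There is therefore a single obstruction. It lies in the top compactly
supported cohomology of this manifold, with coefficients twisted by the
action of $G$ on $U_{l+1}$. By the last remark of Step 1, these are the
orientation coefficients. Hence the group is $\Z$, and it injects into
$H^{q_{l+1}}_{S^1}(Y,Y';\Q)$. The latter injects into
$H^{q_{l+1}}_{S^1}(Y,M;\Q)$, because $(Y'\setminus M)/S^1$ has dimension at
most $q_l$. The image of the obstruction is the pull-back of
$U_{l+1}=\pm U^0_{l+1}$. This is zero, since $f|_Y$ is equivariantly
homotopic in $\Lambda$, relative to $M$, to a map into $\LL^0_l$. The
homotopy extension property now completes the induction.

Finally, $f$ is a weak equivalence on each fixed point set. So the
assertion about $f_m$ follows from (2.2).\fin

\sect{\S 3. Localization and the Pontryagin classes}

The element $h$ acts trivially on $B_2$, and splits $E_2=E\oplus W$ into
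its $+1$ and $-1$ eigenbundles. Note that $H^*_{S^1}(B_2;\Q)=H^*(X;\Q)$,
with $\omega=2z$.

\stat{Theorem 3.1} {\it The rational equivariant Pontryagin classes of $E$
and $W$ over $B_2$ are polynomials in $z$. Those of $W$ and $W^0$ are given
by the same polynomials modulo $z^{n-1}$.}

\pf These classes are $\rho$-invariant, so the first assertion follows from
Lemma 2.1.

We use Bott's Fourier decomposition [Bo]. For $\gamma\in B_1$ and
$0<\mu<1$, consider the self-adjoint operator
$$-(\nabla_t+2\pi\sqrt{-1}\mu)^2-R^{TM}(\cdot,\dot\gamma)\dot\gamma$$
on periodic complex vector fields along $\gamma$. It is invertible, since
the normal Jacobi fields are periodic and the tangential ones are affine.
Its negative spaces therefore form an $S^1$-bundle on $B_1\times(0,1)$,
which is isomorphic to the pull-back of a complex bundle $F$ on $X$. A
field along the $m$-th iterate of $\gamma$ is uniquely a sum
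$\sum_{k=0}^{m-1}e^{2\pi\sqrt{-1}kt}\xi_k(mt)$, with $\xi_k$ periodic along
$\gamma$. Hence
$$E_m\otimes\C\cong(E\otimes\C)\oplus\bigoplus_{k=1}^{m-1}F\otimes\zeta^k.
\eqno(3.1)$$
In particular $W\otimes\C\cong F\otimes\zeta$. So $F$ has rank $2n-2$, and
by Lemma 2.1 its total Chern class is $c(\omega)$, for a polynomial $c$ of
degree less than $n$ with coefficients in $\Z[\frac12]$. It suffices to
show that $c\equiv c^0$ mod $\omega^{n-1}$.

Let $m=3^r$, $r\geq 1$, and take coefficients in $\Z_{(3)}$. The Borel
space of $B_m$ is the circle bundle over $X\times BS^1$ with Euler class
$\omega-mz$, which is not a zero divisor. By Lemma 2.1, the subring of
$H^*_{S^1}(B_m)=H^*(X)[z]/(\omega-mz)$ generated by $z$ is therefore
$$\Z_{(3)}[z]/(m^nz^n).\eqno(3.2)$$
Let $J=\{k:0<k<m,\ k\equiv 1\ {\rm mod}\ 3\}$. By (3.1), the complement of
the $\Z_3$-fixed subbundle of $E_m$ is
$\bigoplus_{k\in J}F\otimes\zeta^k$. So the Thom class of $T_m$ restricts
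to that of $T_m^{\Z_3}$, multiplied by the Euler class
$$\prod_{k\in J}(kz)^{2n-2}\,c(m/k).$$
The map $f_m^*$ is linear over $\Z[z]$, and by Theorem 2.2 it preserves
both Thom classes up to sign. From (3.2) for the round sphere, we get
$$\prod_{k\in J}c(m/k)\equiv\prod_{k\in J}c^0(m/k)\ \ \ {\rm mod}\ \ m^n.
\eqno(3.3)$$
No sign occurs, since both sides are congruent to $1$ mod $3$.

Put $p_i(m)=\sum_{k\in J}k^{-i}$. Since
$k^{-i}+(k+m)^{-i}+(k+2m)^{-i}\equiv 3k^{-i}$ mod $3m$, induction on $r$
gives $p_i(m)\equiv m/3$ mod $m$. So the $3$-adic valuation is
$v_3(p_i(m))=r-1$ for every $i$. Write
$\log(c/c^0)=\sum_{i\geq 1}b_i\omega^i$ as a formal series. Then
$ib_i\in\Z_{(3)}$, and the $3$-adic logarithm of (3.3) reads
$$\sum_{i\geq 1}b_i\,m^ip_i(m)\equiv 0\ \ \ {\rm mod}\ \ m^n.$$
Let $b_j$ be the first nonzero coefficient, if there is one. The $j$-th
term has valuation $v_3(b_j)+(j+1)r-1$. The $i$-th term has valuation at
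least $(i+1)r-1-v_3(i)$, which is larger for all $i>j$ once $r$ is large.
Hence $v_3(b_j)+(j+1)r-1\geq nr$ for all large $r$, and so $j\geq n-1$.\fin

\sect{\S 4. A product formula for the $KO$-Thom classes}

From now on, $n\geq 9$ and $n\equiv 1$ or $2$ mod $8$. Let $\C(k)$ be the
real representation of $G$ on which $S^1$ acts by $\zeta^k$ and $\rho$ by
conjugation. Let $\sigma$ be the determinant character. Choose $j,j'\geq 2$
with $n-1+j\equiv n+j'\equiv 0$ mod $8$, and put
$$R=\C(1)^j\oplus\sigma\oplus\R^{j'}.$$

The bundles $E\oplus\C(1)\oplus\R^{j-2}$ on $B_1$ and $E_2\oplus R$ on
$B_2$ have ranks divisible by $8$. We claim that the first has an
$S^1$-equivariant spin structure and the second a $G$-equivariant one. As
$B_m$ is $2$-connected, the obstructions are the equivariant classes
$w_1,w_2$, and for $G$ these are detected on the subgroups $S^1$ and
$\langle\rho\rangle$. In the round case, $E^0\oplus\C(m)=\R^{n+1}$ on
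$B^0_m$ and $W^0=E^0\otimes_\R\C(1)$. So the first bundle is trivial. The
second is stably a virtual representation whose sum of weights is even, and
in which the eigenvalue $-1$ of $\rho$ has multiplicity $n-1+j$. This
proves the claim in the round case. It follows for $M$ from Theorem 2.2,
since the $w_i$ are given by Steenrod squares of the Thom class.

Let $\UU_1$ and $\UU_2$ be the resulting equivariant $KO$-Thom classes
([ABS], [At]). Write $B=B^0_2$. The Thom isomorphism defines classes of
rank $\pm 1$,
$$y\in KO_{S^1}(B^0_1)=KO(X^0),\qquad u\in KO_G(B),$$
by the relations
$$f_1^*\UU_1=y\,\UU^0_1,\qquad f_2^*\UU_2=u\,\UU^0_2.\eqno(4.1)$$

The spin Thom class of $TM\oplus\R^{j'}$ defines a class
$\tau\in KO^{-j'}(M\times M)$ with supports in the diagonal. With
compatible orientations, we have
$$\tau=(1+\theta)\tau^0,\qquad\theta\in\rKO(S^n)=\Z/2.\eqno(4.2)$$
The $KO$-fundamental class of the spin manifold $M$ is the unique class
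whose slant product with $\tau$ is $1$. Its image in $KO_n({\rm pt})$ is
$\alpha(M)$. Since $\alpha(S^n)=0$, it follows that
$$\theta=0\ \Longrightarrow\ \alpha(M)=0.\eqno(4.3)$$
We pull $\theta$ back to $B$ by $\gamma\mapsto\gamma(0)$, and write
$KO_\rho$ for $KO_{\langle\rho\rangle}$.

\stat{Theorem 4.1} {\it In $KO_\rho(B)=KO(B/\rho)$ one has
$u=v\,(1+\theta)$, where $v$ is the pull-back of a unit of $KO(B/G)$.}

\medskip

We begin with a splitting lemma.

\stat{Lemma 4.2} {\it Stably and $\rho$-equivariantly, $T^0_1$ is a retract
of $\Lambda/M$. Consequently, the map
$\rKO_\rho(T^0_2\wedge S^R)\to\rKO_\rho(K^0_{2+}\wedge S^R)$ is injective.}

\pf Consider the quadruples $(\gamma,e,s,t)$, where $e\perp\gamma(0)$ is a
unit vector of $\R^{n+1}$ and $0\leq s\leq t\leq 1$. They form a bundle
over $\Lambda$ with compact fibre, on which $\rho$ acts by
$(\rho\gamma,-e,1-t,1-s)$. The invariant system of equations
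$$\gamma(s)=e,\qquad\gamma(t)=-e$$
has no solution on the boundary of a fibre, nor over a constant loop. The
Pontryagin-Thom construction gives a stable $\rho$-map from $\Lambda/M$ to
the Thom spectrum of a virtual bundle over the manifold $B^0_1$ of
orthonormal pairs $(\gamma(0),e)$.

We may take $D(E^0)$ to be the family of circles
$$\gamma(t)=w+\sqrt{1-|w|^2}\,(a\cos 2\pi t+b\sin 2\pi t),$$
where $(a,b)\in B^0_1$, $w\perp a,b$ and $|w|\leq 1$. For fixed $(a,b)$,
the only solution is $w=0$, $e=b$, $s=\frac14$, $t=\frac34$. The linearized
equations are
$$\dot w-2\pi\dot s\,a=\dot e=-\dot w-2\pi\dot t\,a,\qquad
\dot w,\dot e\perp a,$$
and they have only the zero solution. So our map restricts to an
equivalence on $T^0_1$. The second assertion follows from the first,
because $\gamma\mapsto\gamma(0)$ is a $\rho$-equivariant retraction onto
$M$.\fin

{\it Proof of Theorem 4.1}. We use a $\rho$-equivariant $KO$-version of the
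product of [GH] (see [KP] for a version at the level of spectra). The
estimate in Step 2 is the one which underlies the computation, in [GH], of
the powers of the Thom class in ordinary cohomology.

{\it Step 1. The product.} By Lemma 4.2, there is a nonequivariant class
$x\in KO^{-j}(\Lambda,M)$ which restricts to $y\,\UU^0_1$ on $T^0_1$. Since
$f_1$ is a homology isomorphism, $x$ restricts to $\UU_1$ on $T_1$. Let
$P(x)$ be its external square. This is equivariant for the exchange of the
two factors of $(\Lambda/M\wedge S^j)^{\wedge 2}$.

Let $Y$ be a finite $\rho$-complex with an equivariant map to $\Lambda$. We
write its points as loops. Let $\rho$ act on $Y\times[0,1]$ by
$(\rho\gamma,1-s)$, and put
$${\cal F}=\{(\gamma,s):\gamma(0)=\gamma(s)\}.$$
On ${\cal F}$, define the loop $\kappa_1(\gamma,s)(t)=\gamma(st)$. Extend
$\kappa_1$ continuously to an invariant neighborhood of ${\cal F}$, and put
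$\kappa_2=\kappa_1\circ\rho$. The class
$$(\kappa_1,\kappa_2)^*P(x)\cdot(\gamma(0),\gamma(s))^*\tau\eqno(4.4)$$
has supports in ${\cal F}$ and away from $s=0,1$, since there one of the
loops $\kappa_i$ is constant. By excision it defines
$$\Theta\in\rKO_\rho(Y_+\wedge S^R),$$
where the interval accounts for the summand $\sigma$ of $R$. Two extensions
of $\kappa_1$ are uniformly close near ${\cal F}$, and hence homotopic
there relative to ${\cal F}$. So $\Theta$ depends only on $x$ and $\tau$.
It is natural in $Y$ and invariant under equivariant homotopy of
$Y\to\Lambda$.

{\it Step 2. Localization on $Y=K_2$.} Take
$\kappa_1(\gamma,s)(t)=\Phi_t(\gamma(st))$. Here $\Phi_t$ is an isotopy of
$M$ which depends smoothly on the pair $(\gamma(0),\gamma(s))$, starts at
the identity, satisfies $\Phi_1(\gamma(s))=\gamma(0)$, and is constant when
the two points agree. Then $\kappa_1$ is continuous into $\LL$, and smooth
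near $B_2\times\{\frac12\}$.

Since $\{\ell<1\}$ deforms onto $M$, we may regard $x$ as a class on $\LL$
with supports in $\{\ell\geq 1\}$. On ${\cal F}$, the Cauchy-Schwarz
inequality gives
$$\ell(\kappa_1)+\ell(\kappa_2)\leq\ell(\gamma)\leq 2.$$
If both terms on the left are at least $1$, then $\gamma\in B_2$ and
$s=\frac12$. So (4.4) has supports in $B_2\times\{\frac12\}$, and $\Theta$
is the image of a class on $T_2\wedge S^R$.

By the Morse-Bott lemma, there is a smooth projection ${\rm pr}$ from a
neighborhood of $B_1$ in $\LL$ to $E$, such that $\ell\geq 1$ on the
preimage of the zero section and $x={\rm pr}^*\UU_1$ near $B_1$. Thus near
$B_2\times\{\frac12\}$, the class (4.4) is the pull-back of
$P(\UU_1)\cdot\tau$ by the equivariant map
$$\Psi=\big({\rm pr}\,\kappa_1,\ {\rm pr}\,\kappa_2,\
\exp_{\gamma(0)}^{-1}\gamma(s)\big)$$
into $E\times E\times TM$.

We claim that the normal derivative $E_2\oplus\sigma\to E\oplus\rho^*E\oplus
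TM$ of $\Psi$ is an isomorphism. The ranks agree by (2.1). Let
$(\xi,\dot s)$ lie in its kernel. The third component gives
$\xi(\frac12)-\xi(0)+\dot s\,\dot\gamma(0)=0$. As $\xi$ is a normal field,
$\dot s=0$ and $\xi(\frac12)=\xi(0)$. The derivatives of $\kappa_1$ and
$\kappa_2$ are then the two halves $\xi_1,\xi_2$ of $\xi$, reparametrized
as closed fields. They are tangent to the preimage of the zero section
under ${\rm pr}$, so the index form $I$ satisfies $I(\xi_i,\xi_i)\geq 0$.
Hence
$$I(\xi,\xi)=2I(\xi_1,\xi_1)+2I(\xi_2,\xi_2)\geq 0.$$
Since $\xi\in E_2$, this gives $\xi=0$ and proves the claim.

Now $P(\UU_1)$ is an equivariant spin Thom class. Indeed, in ranks
divisible by $8$, the graded exchange on the tensor square of the spinor
module and a spin lift of the exchange induce the same automorphism of the
Clifford algebra, so they agree up to sign. Two $\rho$-equivariant spin
Thom classes of a bundle over the simply connected manifold $B_2$ differ by
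a factor $\varepsilon\in\{\pm 1,\pm\sigma\}$. We conclude that on $K_2$,
the class $\Theta$ is the image of $\varepsilon\,\UU_2$.

{\it Step 3. Comparison.} By Theorem 2.2, (4.1) and naturality, the class
$\Theta$ on $K^0_2$ is the image of $\varepsilon\,u\,\UU^0_2$. We can also
apply Step 2 to the round metric, with the same classes $x$ and $\tau$.
These now appear as $y\,\UU^0_1$ and $(1+\theta)\tau^0$. So $\Theta$ is
also the image of $\varepsilon^0N(y)(1+\theta)\,\UU^0_2$, where
$$N(y)\in KO_\rho(X^0)=KO(B/G)$$
is the pull-back of $P(y)$ by $({\rm id},\rho)$. By Lemma 4.2, the two
classes on $T^0_2\wedge S^R$ are equal. Finally, $N(y)$ has rank one, and
$\sigma$ defines a line bundle on $B/G$. Both are therefore units of
$KO(B/G)$.\fin

\sect{\S 5. A vanishing theorem on the Stiefel manifold}

The manifold $B$ consists of the loops $a\cos 4\pi t+b\sin 4\pi t$ with
$(a,b)$ orthonormal. On a space where $h$ acts trivially, $KO_G$ splits as
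$KO_G^+\oplus KO_G^-$ according to the action of $h$ on the fibres. We have
$KO_G^+(B)=KO(B/G)$. Write $u=u_++u_-$ accordingly.

Fix $p\in S^n$ and let $S_p=\{a=p\}\subset B$. This is an $(n-1)$-sphere,
on which $\rho$ is the antipodal map. Let $L=G\times_{\langle\rho,h\rangle}
S_p$, with its natural $G$-map to $B$.

\stat{Theorem 5.1} {\it The pull-back of $u_-$ to $KO_G(L)$ is zero.}

\medskip

Put $\beta=e^\omega-1$. The quotient of $H^*(X^0;\Q)$ by $\omega^{n-1}$,
and also by $\eta$ if $n$ is odd, is $\Q[\beta]/(\beta^{n-1})$. For
$\xi\in KO_G^-(B)$, the class $\xi_\C\otimes\zeta^{-1}$ descends to $X^0$.
Let $\phi(\xi)\in\Q$ be the coefficient of $\beta^{n-2}$ in its Chern
character.

\stat{Lemma 5.2} {\it The class $u_-$ has rank zero, and $\phi(u_-)=0$.}

\pf Let $\ch$ be the $S^1$-equivariant Chern character of the
complexification. Let $\ch_h$ be the character at $h$: one restricts to the
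fixed point set of $h$ and takes the difference of the characters of the
two eigenbundles. With $U(\cdot)$ denoting cohomological Thom classes, one
has the standard formulas
$$\ch(\UU_2)=\pm\frac{U(E_2\oplus R)}{\widehat A(E\oplus W\oplus R)},\qquad
\ch_h(\UU_2)=\pm\frac{U(E\oplus R^h)}{\widehat A(E\oplus R^h)}
\prod_i2\cosh\frac{\nu_i}2,$$
where the $\pm\nu_i$ are the Chern roots of $(W\oplus\C(1)^j)\otimes_\R\C$.
By Theorem 3.1, the factors multiplying the Thom classes are invertible
power series in $z$. So they commute with $f_2^*$. Theorems 2.2 and 3.1 now
show that each of
$$\ch(u)=\ch(u_+)+\ch(u_-),\qquad\ch_h(u)=\ch(u_+)-\ch(u_-)$$
is congruent to $\pm\widehat A(E^0)/\widehat A(E)$ modulo $z^{n-1}$.

A real $S^1$-bundle on the simply connected manifold $B$ has an invariant
orientation. If $h$ acts on it by $-1$, its rank is thus even. So $u_-$ has
even rank, and the two signs above agree. Hence $\ch(u_-)\equiv 0$ mod
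$z^{n-1}$.\fin

Let $\Sigma\supset B$ be the $(2n+1)$-sphere of all maps
$a\cos 4\pi t+b\sin 4\pi t$ with $a,b\in\R^{n+1}$ and $|a|^2+|b|^2=2$.

\stat{Lemma 5.3} {\it The cokernel of $KO_G^-(\Sigma)\to KO_G^-(B)$ is
cyclic.}

\pf Let $\rho'(t)=\frac14-t$. It acts by $(a,b)\mapsto(-a,b)$, while $\rho$
acts by $(a,b)\mapsto(a,-b)$. The group $D=\langle\rho,\rho'\rangle$ is
dihedral of order $8$, with $(\rho\rho')^2=h$. Rotating an ellipse to its
major axis gives
$$\Sigma\setminus B=G\times_DZ,\qquad
Z=\{a\perp b,\ |a|>|b|\}\cong TS^n.$$
So the cokernel embeds in the part ${\cal A}$ of $\rKO{}^1_D(Z^+)$ on which
$h=-1$. Here $Z^+$ is the one-point compactification.

Let $\Gamma=D/\langle h\rangle=(\Z/2)^2$. Let $\chi,\chi'$ be its real
characters with kernels $\langle\rho'\rangle$ and $\langle\rho\rangle$
respectively. Adding the normal line of $S^n$ gives
$Z\times\chi\chi'\cong S((n+1)\chi')\times(n+1)\chi$, where $S(\cdot)$ is
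the unit sphere. We thus have an exact sequence
$$k(V_1)\to{\cal A}\to k(V_2),\eqno(5.1)$$
where $k(V)$ is the part of $\rKO{}^0_D(S^V)$ on which $h=-1$, and
$V_1,V_2$ are the virtual representations
$$V_1=(n+1)\chi-\chi\chi'-1,\qquad V_2=(n+1)(\chi+\chi')-\chi\chi'-2.$$

A class $Q\in H^2(\Gamma;\Z/2)$ is a quadratic form on $\Gamma$. It
determines a central extension, and a twisted theory $KO_Q$ in which the
central element acts by $-1$. The value of $KO_Q$ at a point is the
$K$-theory of the twisted group algebra $A=\R_Q[\Gamma]$, in which
$g^2=(-1)^{Q(g)}$. The extension $D$ corresponds to $ww'$, where
$w=w_1(\chi)$ and $w'=w_1(\chi')$.

Write $V=V'+\psi$, with $V'$ orientable of dimension $d$ and $\psi$ either
zero or a nontrivial character. The twisted Thom isomorphism (cf. [DK])
gives
$$k(V)\cong\rKO{}^{-d}_Q(S^\psi),\qquad Q=ww'+w_2(V').$$
This is the Thom isomorphism of [At], applied to a central extension of $D$
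on which $V'$ is spin. If $\psi\neq 0$, put $A'=\R_Q[\ker\psi]$. Then there
is an exact sequence
$$KO^{i-1}(A)\to KO^{i-1}(A')\to\rKO{}^i_Q(S^\psi)\to KO^i(A)\to KO^i(A'),$$
whose outer maps are restriction of modules. The four cases are as follows.
$$\begin{array}{c|c|c|c|c|c|c}
n\ {\rm mod}\ 8&V&\psi&d\ {\rm mod}\ 8&Q&A&A'\\ \hline
1&V_1&\chi\chi'&-1&ww'+w'^2&M_2(\R)&\R\oplus\R\\
1&V_2&\chi\chi'&0&ww'&M_2(\R)&\C\\
2&V_1&\chi'&0&(w+w')^2&\C\oplus\C&\C\\
2&V_2&0&3&(w+w')^2&\C\oplus\C&
\end{array}$$
Recall that $KO^1({\rm pt})=0$ and $KU^{\rm odd}({\rm pt})=0$. In the first
row, $k(V)$ is the cokernel of the diagonal $\Z\to\Z^2$. In the second, it
is the kernel of an isomorphism $\Z\to\Z$. In the third, it is the kernel
of the sum $\Z^2\to\Z$. In the fourth, it is zero. So $k(V_1)=\Z$ and
$k(V_2)=0$ in both congruence classes, and ${\cal A}$ is cyclic by
(5.1).\fin

{\it Proof of Theorem 5.1}. Put $r=2^{[n/2]}$. Since $n\equiv 1,2$ mod $8$,
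there is a linear map ${\rm cl}$ from $\R^{n+1}$ to the symmetric
endomorphisms of $\R^{2r}$ with ${\rm cl}(a)^2=|a|^2$ ([ABS]). For
$\gamma\in B$, let ${\cal S}_\gamma$ be the space of maps
$$\lambda(t)=\lambda_1\cos 2\pi t+\lambda_2\sin 2\pi t,\qquad
\lambda_1,\lambda_2\in\R^{2r},$$
such that ${\rm cl}(\gamma(t))\lambda(t)=\lambda(t)$ for all $t$. This
condition says that ${\rm cl}(a)\lambda_1=\lambda_1$ and
$\lambda_2={\rm cl}(b)\lambda_1$. So ${\cal S}$ is a $G$-bundle of rank $r$
on which $h=-1$, and evaluation gives a $G$-isomorphism
$${\cal S}\otimes_\R\C(1)\cong\R^{2r}.\eqno(5.2)$$
Hence $\ch({\cal S}_\C\otimes\zeta^{-1})=2r/(2+\beta)$, and
$$\phi({\cal S})=\pm r/2^{n-2}\notin\Z_{(2)}.$$
On the other hand, $KU_{S^1}(\Sigma)$ is generated by $\zeta^{\pm 1}$. So
$\phi$ takes integer values on the image of $KO_G^-(\Sigma)$.

Localize the cokernel of Lemma 5.3 at $2$. Its submodules are totally
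ordered, and $\phi$ maps it to $\Q/\Z_{(2)}$. By Lemma 5.2, this map kills
$u_-$ but not ${\cal S}$. So the class of $u_-$ is a multiple of that of
$2{\cal S}$. In other words,
$$k_0u_-=2k_1{\cal S}+\xi|_B,\qquad\xi\in KO_G^-(\Sigma),\eqno(5.3)$$
for some integers $k_0,k_1$ with $k_0$ odd.

We restrict (5.3) to $KO_G^-(L)=KO_\rho(S_p)=KO(\R P^{n-1})$. On $S_p$, the
map $\lambda\mapsto\lambda(0)$ is a $\rho$-invariant trivialization of
${\cal S}$. So ${\cal S}$ restricts to $r$, and (5.2) gives
$r(1-\sigma)=0$.

The inclusion $S_p\to\Sigma$ is $\rho$-homotopic to the constant map at
$(\sqrt2\,p,0)$. So $\xi$ restricts to its fibre at that point, say
$k_2+k_3\sigma$. The element $\rho'$ preserves the connected fixed point
set $\{b=0\}$ of $\rho$ in $\Sigma$, and it anticommutes with $\rho$ on
$\xi$. It therefore exchanges the two eigenbundles of $\rho$, and
$k_2=k_3$. Since $u_-$ has rank zero, $k_2=-k_1r$. Thus $k_0u_-$ restricts
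to $k_1r(1-\sigma)=0$. As $\rKO(\R P^{n-1})$ is a $2$-group, the theorem
follows.\fin

\sect{\S 6. Proof of Theorem 1.2}

We may assume that $n\equiv 1$ or $2$ mod $8$. The quotient $L/\rho$ is
$$\overline L=(S^{n-1}\times\R/\Z)/\big((b,t)\sim(-b,-t)\big).$$
It is a circle bundle over $L/G=\R P^{n-1}$, with the section $t=0$. The
map $\overline L\to S^n$ induced by $\gamma\mapsto\gamma(0)$ is
$(b,t)\mapsto p\cos 2\pi t+b\sin 2\pi t$.

By Theorems 4.1 and 5.1, we have $1+\theta=v^{-1}u_+$ in $KO(\overline L)$.
The right hand side is pulled back from $\R P^{n-1}$. The left hand side
restricts to $1$ on the section, which maps to the point $p$. So $\theta$
pulls back to zero on $\overline L$.

Collapsing the section to a point turns $\overline L$ into $\R P^n$. Since
the section is a retract, $\rKO(\R P^n)\to KO(\overline L)$ is injective.
The induced map $\R P^n\to S^n$ collapses the hyperplane $t=\frac12$. Hence
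$\theta$ lies in the kernel of the first map in the exact sequence
$$\rKO(S^n)\to\rKO(\R P^n)\to\rKO(\R P^{n-1}).$$
For $n\equiv 1,2$ mod $8$, the middle group has twice the order of the last
one, by Adams [Ad, Theorem 7.4]. So the first map is nonzero, and therefore
injective on $\rKO(S^n)=\Z/2$. Thus $\theta=0$, and $\alpha(M)=0$ by
(4.3).\fin

\noindent{\it Remark 6.1} The smooth structure enters the proof only
through the class $\theta$ of (4.2). The argument therefore does not decide
Besse's question for exotic spheres with $\alpha=0$. Theorems 2.2 and 3.1,
however, hold for every homotopy sphere of dimension at least five with a
Besse metric.

\bigskip\bigskip

\noindent{\bf References}

\begin{list}{}{\setlength{\leftmargin}{0pt}}

\item {[Ad]} J. F. Adams, Vector fields on spheres. {\it Ann. of Math.} 75
(1962), 603-632.

\item {[At]} M. F. Atiyah, Bott periodicity and the index of elliptic
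operators. {\it Quart. J. Math.} 19 (1968), 113-140.

\item {[ABS]} M. F. Atiyah, R. Bott and A. Shapiro, Clifford modules.
{\it Topology} 3, Suppl. 1 (1964), 3-38.

\item {[AH]} M. F. Atiyah and F. Hirzebruch, Spin-manifolds and group
actions. {\it Essays on Topology and Related Topics}, Springer (1970),
18-28.

\item {[BB]} L. B\'erard-Bergery, Quelques exemples de vari\'et\'es
riemanniennes o\`u toutes les g\'eod\'esiques issues d'un point sont
ferm\'ees et de m\^eme longueur, suivis de quelques r\'esultats sur leur
topologie. {\it Ann. Inst. Fourier} 27 (1977), 231-249.

\item {[Be]} A. L. Besse, {\it Manifolds All of Whose Geodesics Are
Closed}. Ergeb. Math. Grenzgeb. 93, Springer (1978).

\item {[Bo]} R. Bott, On the iteration of closed geodesics and the Sturm
intersection theory. {\it Comm. Pure Appl. Math.} 9 (1956), 171-206.

\item {[COS]} K. Cieliebak, A. Oancea and E. Shelukhin, Resonances and
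string point invertibility for compact rank one symmetric spaces.
arXiv:2608.04691.

\item {[DK]} P. Donovan and M. Karoubi, Graded Brauer groups and $K$-theory
with local coefficients. {\it Publ. Math. IHES} 38 (1970), 5-25.

\item {[GH]} M. Goresky and N. Hingston, Loop products and closed
geodesics. {\it Duke Math. J.} 150 (2009), 117-209.

\item {[H]} N. Hitchin, Harmonic spinors. {\it Adv. Math.} 14 (1974), 1-55.

\item {[KP]} L. Kenigsberg and N. Porcelli, Obstructions to homotopy
invariance of loop coproduct via parametrised fixed-point theory.
arXiv:2407.13662.

\item {[L]} R. Lee, Non-existence of free differentiable actions of $S^1$
and $\Z_2$ on homotopy spheres. {\it Proc. Conf. on Transformation Groups
(New Orleans, 1967)}, Springer (1968), 208-209.

\item {[M]} L. Menichi, String topology for spheres. {\it Comment. Math.
Helv.} 84 (2009), 135-157.

\item {[QT]} C. Qian and Z. Tang, Isoparametric functions on exotic
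spheres. {\it Adv. Math.} 272 (2015), 611-629.

\item {[RW]} M. Radeschi and B. Wilking, On the Berger conjecture for
manifolds all of whose geodesics are closed. {\it Invent. Math.} 210
(2017), 911-962.

\item {[S]} S. Stolz, Simply connected manifolds of positive scalar
curvature. {\it Ann. of Math.} 136 (1992), 511-540.

\item {[TZ]} Z. Tang and W. Zhang, $\eta$-invariant and a problem of
B\'erard-Bergery on the existence of closed geodesics. {\it Adv. Math.} 254
(2014), 41-48.

\item {[We]} A. Weinstein, On the volume of manifolds all of whose
geodesics are closed. {\it J. Diff. Geom.} 9 (1974), 513-517.

\item {[Wi]} B. Wilking, Index parity of closed geodesics and rigidity of
Hopf fibrations. {\it Invent. Math.} 144 (2001), 281-295.

\item {[Y]} C. T. Yang, Odd-dimensional wiedersehen manifolds are spheres.
{\it J. Diff. Geom.} 15 (1980), 91-96.

\end{list}

\end{document}
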